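\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\hkr}{h_{\mathrm{Kr}}}
\newcommand{\hpa}{h_{\mathrm{Pa}}}
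\newcommand{\hpo}{h_{\mathrm{Po}}}

\title{Zero Poisson entropy kills Krengel entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Poisson entropy of a conservative measure-preserving transformation is always at least its Krengel entropy. We also construct ergodic infinite-measure-preserving transformations whose Parry, Krengel and Poisson entropies are any three prescribed values $0\le\alpha\le\beta\le\gamma\le\infty$. This determines all the possible values of the three entropies, and shows in particular that Parry entropy and Krengel entropy can differ.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Three entropies for infinite transformations}

Let $T$ be an invertible conservative transformation of a standard $\sigma$-finite space $(X,\mathcal B,\mu)$, preserving $\mu$. All logarithms are in base $2$. Kolmogorov's entropy has been extended to this setting in three ways.

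The \emph{Krengel entropy}~\cite{Kr} is
$$\hkr(T):=\sup_{0<\mu(A)<\infty}\mu(A)\,h(T_A),$$
where $T_A$ is the map induced on $A$, endowed with the normalized measure $\mu_A$. When $T$ is ergodic, every such $A$ achieves the supremum. The \emph{Parry entropy}~\cite{Pa} is
$$\hpa(T):=\sup H_\mu(\cD\mid T^{-1}\cD),$$
where $\cD$ ranges over the $\sigma$-finite sub-$\sigma$-algebras satisfying $T^{-1}\cD\subset\cD$. The \emph{Poisson entropy}~\cite{Roy} is $\hpo(T):=h(T_*)$, where the Poisson suspension $T_*$ applies $T$ to each point of a Poisson process of intensity $\mu$.

Parry proved that $\hpa\le\hkr$, with equality for quasi-finite transformations. Janvresse, Meyerovitch, Roy and de la Rue~\cite{JMRR} proved that $\hpa\le\hpo$, and that the three entropies agree in the quasi-finite case. Janvresse and de la Rue~\cite{JR} then gave an example with $\hkr=0<\hpo$. They asked whether $\hkr\le\hpo$ always holds, whether at least $\hpo=0$ implies $\hkr=0$, and the corresponding questions for Parry entropy. They also recalled the older problem of whether $\hpa=\hkr$ in general. To our knowledge these questions have remained open. The next two theorems answer them.

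\begin{theo}\label{th:ineq}
Every invertible conservative measure-preserving transformation satisfies $\hkr(T)\le\hpo(T)$.
\end{theo}

\begin{theo}\label{th:range}
For all $0\le\alpha\le\beta\le\gamma\le\infty$, there is an ergodic conservative infinite-measure-preserving transformation $T$ with
$$\hpa(T)=\alpha,\qquad \hkr(T)=\beta,\qquad \hpo(T)=\gamma.$$
\end{theo}

Thus $\hpa\le\hkr\le\hpo$ is the only constraint on the three entropies. The theorem of~\cite{JR} amounts to the existence of one triple $(0,0,\gamma)$ with $\gamma>0$.

The examples are built in Section~\ref{sec:construction}. Section~\ref{sec:key} contains the key estimate, a lower bound on the entropy of a Poisson superposition of random finite sets. Both theorems are deduced in Section~\ref{sec:poisson}.

\subsection{Two known facts}

The transformation $T$ is of type $\mathbf{II}_\infty$ if it has no invariant set of finite positive measure. For such transformations we use the following results of~\cite{JMRR}. First, Poisson entropy is linear: replacing $\mu$ by $t\mu$ multiplies $\hpo$ by $t$. Second \cite[Proposition~7.1]{JMRR}, let $\cC=T^{-1}\cC$ be a $\sigma$-finite factor, let $\cC^*$ be the corresponding factor of $T_*$, and let $A\in\cC$ be a set of finite measure met by almost every orbit. Then
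\begin{equation}\label{eq:relative}
\sup_{\cD}H_\mu(\cD\mid T^{-1}\cD\vee\cC)=h(T_*\mid\cC^*)=\mu(A)\,h(T_A\mid\cC\cap A),
\end{equation}
where $\cD$ ranges over the same $\sigma$-algebras as above.

\section{Construction}\label{sec:construction}

As in~\cite{JR}, we build a tower, and the digits of an odometer supply randomness to the return times. These times are chosen so that their differences do not repeat, as in Ryzhikov's rank-one Sidon constructions~\cite{Ry}.

\subsection{The induced transformation}

The parameters are $m>0$, $d\in\{0,1,\infty\}$, $s\in[0,\infty]$, and a countable probability space $\Gamma$ of entropy $H(\Gamma)\in[0,\infty]$. Set $L_0:=1$ and
$$q_n:=\max\bigl(2^{n+1},\lceil 2^{\min(s,n)L_n}\rceil\bigr),\qquad L_{n+1}:=q_nL_n,$$
so that $(\log q_n)/L_n\to s$. Let
$$A:=\prod_{n\ge0}\{0,\dots,q_n-1\}\times\bigl(\{0,1\}^d\bigr)^{\ZZ}\times\Gamma^{\ZZ}.$$
We give $A$ the measure equal to $m$ times the product probability, digits and bits being uniform. Let $S$ be the product of the odometer and the two shifts. It is ergodic, with entropy $d+H(\Gamma)$.

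Denote the odometer digits by $i_0,i_1,\dots$, and let $B_n:=\{i_0=\dots=i_{n-1}=0\}$. The visits to $B_n$ cut each $S$-orbit into \emph{$n$-blocks} of $L_n$ points. An $(n+1)$-block consists of $q_n$ consecutive $n$-blocks, and $i_n$ is the \emph{rank} of the $n$-block among them. By the Borel--Cantelli lemma, almost surely $0<i_n<q_n-1$ for all large $n$. In particular, two points of an orbit always lie in a common block.

Each point of $A$ carries a symbol in $\{0,1\}^d$, namely its coordinate $0$ in the second factor. The \emph{type} of an $n$-block consists of its rank and of the first $\min(d,n)$ bits of each of its $L_n$ symbols. It determines the types of all the sub-blocks. The set $B_{n,\tau}\subset B_n$ of first points of $n$-blocks of type $\tau$ has measure
\begin{equation}\label{eq:rho}
\rho_n=\frac m{L_n}\,2^{-e_nL_n},\qquad\text{where } e_n:=\min(d,n)+\frac{\log q_n}{L_n}\longrightarrow d+s .
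\end{equation}

\subsection{The return times}

We define by induction a tower $T$ over $S$. Suppose that the return times inside an $n$-block are defined and depend only on its type. Let $R_n$ be the largest time between the first and the last point of an $n$-block (so $R_0=0$), and put $C_n:=2R_n+L_{n+1}$. Number the types of $(n+1)$-blocks $\tau=0,1,2,\dots$ In an $(n+1)$-block of type $\tau$, we make the sub-block of rank $i$ start at time
$$C_n\bigl(2^{\tau q_n+i}-2^{\tau q_n}\bigr)$$
after the first one. This defines the return time almost everywhere on $A$. For each $n$, it assigns a return time at least $L_{n+1}$ to a new set of measure at least $m/L_{n+1}$. Hence $T$ is ergodic, conservative, and preserves an infinite measure $\mu$. We denote by $\cC$ the factor obtained by forgetting the $\Gamma$-coordinates, and by $\pi$ the factor map.

Let $z$ and $T^kz$ be two points of $A$, with $k>0$. Their \emph{signature} is the quadruple $(n,\tau,i,j)$ such that they lie in a common $(n+1)$-block of type $\tau$, in sub-blocks of ranks $i<j$.

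\begin{lemma}\label{lem:sidon}
Consider two such pairs, with time differences $k$ and $k'$, the first having signature $(n,\tau,i,j)$. If $|k-k'|<L_{n+1}$, then the two pairs have the same signature.
\end{lemma}

\begin{proof}
We have $|k-C_n(2^{\tau q_n+j}-2^{\tau q_n+i})|\le R_n$, and $R_n+L_{n+1}\le k\le R_{n+1}$. The second estimate separates different values of $n$. For a given $n$, the positive integers $2^a-2^b$ are pairwise distinct, so different signatures give time differences at least $C_n-2R_n=L_{n+1}$ apart.
\end{proof}

\subsection{Krengel and Parry entropies}

\begin{lemma}\label{lem:generator}
If $0<\mu(B)<\infty$, then $\cC\subset\sigma(T^{-t}B,\ t\ge0)$ modulo $\mu$.
\end{lemma}

\begin{proof}
Choose $K$ such that $B':=B\cap\bigcup_{k=0}^KT^kA$ has measure larger than $\frac9{10}\mu(B)$. We work on an invariant set of full measure where $0<i_n<q_n-1$ eventually, and where Hopf's ratio ergodic theorem holds for the countably many sets used below. The spaces being standard, it is enough to show that two points $x,x'$ of this set which visit $B$ at the same nonnegative times satisfy $\pi x=\pi x'$.

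Let $z,z'$ be the first visits of $x,x'$ to $A$, and let $n$ be large. Along the orbit of $x$, let $t_1$ be the starting time of the $n$-block following that of $z$, and let $t_2$ be the last time of the $(n+1)$-block of $z$. At least half of the visits of $x$ to $A$ during $[0,t_2]$ occur in $[t_1,t_2]$. So a proportion at least $\frac12-o(1)$ of its visits to $B$ during $[0,t_2]$ occur in $[t_1,t_2]$. Among the times $t\le t_2$ of visit to $B$, those for which $T^tx\notin B'$ or $T^tx'\notin B'$ form a proportion at most $\frac15+o(1)$. Hence there is $t\in[t_1,t_2]$ such that $T^tx$ and $T^tx'$ are both in $B'$.

Pair $z$ with the last visit of $x$ to $A$ up to time $t$, and do the same for $z'$. The first pair has a signature of the form $(n,\tau,i,j)$, and the two time differences agree up to a constant independent of $n$. By Lemma~\ref{lem:sidon}, the $(n+1)$-blocks of $z$ and $z'$ have the same type for all large $n$. Thus the odometer digits of $z$ and $z'$ eventually agree, and their sequences of symbols agree after the corresponding shift. Therefore $\pi x'=T^l\pi x$ for some $l\in\ZZ$.

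Let $E$ belong to a countable algebra generating the factor space. We compute the frequency of the event $T^t\pi x'\in E$ among the times $t$ of visit to $B$, first along $x'$ and then along $x$. This gives
$$\mu(B\cap\pi^{-1}E)=\mu(B\cap\pi^{-1}T^{-l}E).$$
So $\pi_*(\mu|_B)$ is a finite, absolutely continuous, $T^l$-invariant measure. As the factor is ergodic with infinite measure, this forces $l=0$.
\end{proof}

By Lemma~\ref{lem:generator}, every $\sigma$-finite $\cD$ with $T^{-1}\cD\subset\cD$ contains $\cC$, and so does $T^{-1}\cD$. With~\eqref{eq:relative}, we obtain
\begin{equation}\label{eq:pakr}
\hpa(T)=mH(\Gamma),\qquad \hkr(T)=m\bigl(H(\Gamma)+d\bigr).
\end{equation}
The Poisson entropy of $T$ is computed in Section~\ref{sec:examples}.

\section{Poisson superposition lemma}\label{sec:key}

Let $\Omega$ be a finite set, and let $\nu$ be a finite measure on the nonempty subsets of $\Omega$. We call \emph{particles} the points $W\subset\Omega$ of a Poisson process of intensity $\nu$. Their \emph{superposition} is $Y^\nu:=\sum_W\one_W$. We write $|Y|:=\sum_{v\in\Omega}Y_v$ and $\|\nu\|:=\EE|Y^\nu|$. In analogy with the spread measures of~\cite{FKNP}, we say that $\nu$ is \emph{$u$-spread} if
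$$\nu\{W:W\supset F\}\le2^{-u|F|}\qquad\text{for every nonempty }F\subset\Omega.$$

\begin{prop}\label{prop:key}
For every $\eta\in(0,1/2)$ there is $u_0$ with the following property. For each $u\ge u_0$ there is $t=t(\eta,u)>0$ such that, for every finite set $\Omega$ and every $u$-spread $\nu$,
$$H(Y^{t\nu})\ge(1-2\eta)\,u\,t\,\|\nu\|.$$
\end{prop}

The point is that $t$ does not depend on $\Omega$ or on the size of the particles. The difficulty is that $Y^{t\nu}$ does not tell which points belong to the same particle. We shall show that, at a suitable intensity, some pieces of particles can nevertheless be recognized, and that these pieces look independent. The tool is a lemma on random partitions.

\subsection{Random partitions}

For a partition $\cP$ of a finite set $V$, let $\cA(\cP)\subset\FF_2^V$ be the algebra of functions which are constant on each part. Its dimension is the number $|\cP|$ of parts, and every subalgebra containing $\one$ has this form. If $\Pi$ is a random partition of $V$, we call \emph{colourings} of $\Pi$ random vectors which, given $\Pi$, are independent and uniform on $\cA(\Pi)$. Throughout this section, the constants in $O(\cdot)$ are absolute.

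\begin{lemma}\label{lem:partition}
Let $c_0,c,c'$ be colourings of $\Pi$, and let $\varepsilon:=H(c)-H(c\mid c_0,c')$. There is a partition $\cP$ of $V$, which is a function of $c_0$, such that
$$H\bigl(c\bmod\cA(\cP)\mid c_0\bigr)=O(\varepsilon),\qquad \EE|\cP|\le H(c)+O(\varepsilon).$$
\end{lemma}

We use two published theorems. The first is the entropic form of Marton's conjecture, due to Gowers, Green, Manners and Tao~\cite[Theorem~1.8]{GGMT}. If $\xi_1,\xi_2$ are independent copies of an $\FF_2^V$-valued variable $\xi$, and $\delta:=H(\xi_1+\xi_2)-H(\xi)$, it provides a subspace $K$ such that
$$H(\xi\bmod K)+\tfrac12\bigl(\dim K-H(\xi)\bigr)\le6\delta.$$
(The left-hand side is the Ruzsa distance from $\xi$ to the uniform law on $K$.) Since $H(\xi)\le H(\xi\bmod K)+\dim K$, it follows that
\begin{equation}\label{eq:pfr}
H(\xi\bmod K)\le12\delta,\qquad\dim K\le H(\xi)+12\delta.
\end{equation}
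The second is Kneser's theorem for codes, due to Mirandola and Z\'emor~\cite[Theorem~3.3]{MZ}. If $J\subset\FF_2^V$ is a nonzero subspace and $J^2$ is the span of the pointwise products of two elements of $J$, then
\begin{equation}\label{eq:kneser}
\dim\{x\in\FF_2^V:\ xJ^2\subset J^2\}\ge2\dim J-\dim J^2.
\end{equation}

The first step below is an instance of the entropic Balog--Szemer\'edi--Gowers argument (see~\cite{GGMT}). The second and third steps are a form of the comparison between analytic rank and slice rank of trilinear forms~\cite{AKZ,La}.

\begin{proof}[Proof of Lemma~\ref{lem:partition}]
We may assume that $V$ is nonempty.

\emph{Step 1: the colouring is close to a subspace.}
Let $c_1,c_2$ be copies of $c$ which are conditionally independent given $c_0$. Then $H(c_0,c_1,c_2)\ge3H(c)-2\varepsilon$, and each $c_i+c_0$ has the law of $c$. Each of the pairs $(c_1,c_2)$ and $(c_1+c_0,c_2+c_0)$ determines $c_1+c_2$, and together they determine $(c_0,c_1,c_2)$. By submodularity,
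$$H(c_1+c_2)+H(c_0,c_1,c_2)\le4H(c).$$
Hence $H(c_1+c_2\mid c_0)\le H(c\mid c_0)+3\varepsilon$. Applying~\eqref{eq:pfr} for each value of $c_0$, we get a subspace $K=K(c_0)$ with
\begin{equation}\label{eq:K}
H(c\bmod K\mid c_0)=O(\varepsilon),\qquad\EE\dim K\le H(c)+O(\varepsilon).
\end{equation}
The conditional law of $c$ is invariant under addition of $\one$. So whenever $\one\notin K$, the class of $c$ modulo $K$ has entropy at least $1$. We can therefore add $\one$ to $K$ and keep~\eqref{eq:K}.

\emph{Step 2: this subspace is almost stable under products.}
For $x\in\FF_2^V$, let $M_x:K\to\FF_2^V/K$ be the map $y\mapsto xy\bmod K$, and let $\kappa(x)$ be its rank. Note that $\kappa(x+x')\le\kappa(x)+\kappa(x')$. If $c''$ is another colouring, then $(c_0,cc'+c'')$ has the law of $(c_0,c)$. Therefore $H(cc'\bmod K\mid c_0)=O(\varepsilon)$. Given $c_0$, $c'$, $c\bmod K$ and $cc'\bmod K$, the vector $c$ lies in a known coset of $\ker M_{c'}$. Hence
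$$H(c)-\varepsilon=H(c\mid c_0,c')\le\EE\bigl[\dim K-\kappa(c')\bigr]+O(\varepsilon),$$
which gives $\EE\kappa(c')=O(\varepsilon)$.

We now fix the value of $c_0$, and let $\xi$ have the conditional law of $c$. Put $e:=\dim K$ and
$$k:=e-H(\xi\mid\xi\bmod K)+2\,\EE\kappa(\xi).$$
The average of $k$ over $c_0$ is $O(\varepsilon)$.

Let $x\in K$ be the sum of two copies of $\xi$ which have the same class modulo $K$, and are independent given this class. Given $x$, let $y$ be uniform on $\ker M_x$. Then $\EE\kappa(x)\le2\,\EE\kappa(\xi)\le k$, and
$$H(x,y)=H(x)+e-\EE\kappa(x)\ge2e-k.$$
Thus $H(x\mid y)\ge e-k$. As $x\in\ker M_y$, this gives $\EE\kappa(y)\le k$. Choose a value of $x$ with $\kappa(x)+\EE[\kappa(y)\mid x]\le2k$, and set $K_0:=\ker M_x$. This subspace contains $\one$ and has codimension at most $2k$ in $K$. The average of $\kappa$ over $K_0$ is at most $2k$, so subadditivity gives $\kappa\le4k$ on all of $K_0$.

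\emph{Step 3: compression.}
Consider any linear space of linear maps over $\FF_2$, and let $M_0$ be an element of maximal rank $r$. We claim that each element $M$ induces a map $\ker M_0\to\operatorname{coker}M_0$ of rank $r'\le r/2$. Indeed, in suitable bases, $M_0$ and $M$ have corresponding submatrices
$$\begin{pmatrix}I_r&0\\0&0\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}P&Q\\Q'&I_{r'}\end{pmatrix},$$
so that
$$2r\ge\rk M+\rk(M+M_0)\ge2r'+\rk(P-QQ')+\rk(I_r+P-QQ')\ge2r'+r.$$
The induced maps again form a linear space. By iteration, all the original maps send a common subspace of codimension at most $2r$, which contains their common kernel, into a common subspace of dimension at most $2r$.

We apply this to $\{M_y:y\in K_0\}$, whose common kernel contains $\one$. We get subspaces $U\subset K\subset U'$ with
$$\one\in U,\qquad\dim U\ge e-8k,\qquad\dim U'\le e+8k,\qquad K_0U\subset U'.$$

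\emph{Step 4: the partition.}
Let $J:=K_0\cap U$. Then $\one\in J$, $\dim J\ge e-10k$ and $J^2\subset U'$. The set $\{x:xJ^2\subset J^2\}$ is an algebra containing $\one$, which we write $\cA(\cP)$. It is contained in $U'$ because $\one\in J^2$, and it has dimension at least $e-28k$ by~\eqref{eq:kneser}. Since also $K\subset U'$, we obtain
$$|\cP|\le e+8k,\qquad H\bigl(\xi\bmod\cA(\cP)\bigr)\le H(\xi\bmod K)+36k.$$
It remains to average over $c_0$ and to use~\eqref{eq:K}.
\end{proof}

\subsection{Colourings of a superposition}

Let $Y=Y^\nu$, and let $V(Y):=\{(v,l):v\in\Omega,\ 1\le l\le Y_v\}$ be the set of \emph{copies} of points. We give every point of every particle an independent uniform mark in $[0,1]$. The copy $(v,l)$ is assigned to the particle with the $l$-th smallest mark at $v$. The particles then form a random partition of $V(Y)$. If $Y$ is a sum of independent superpositions, the marks identify the copies of each summand, in order, with a subset of $V(Y)$. Set
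$$\widetilde H(\nu):=H(Y^\nu)-\EE\sum_{v}\log(Y_v^\nu!),\qquad\phi_i(\nu):=2^i\widetilde H(2^{-i}\nu)\quad(i\ge0),$$
and let $\Delta_i:=\phi_{i+1}(\nu)-\phi_i(\nu)$.

A colouring $c$ of the particles splits $Y$ into two independent superpositions $Y',Y''$ of intensity $\nu/2$. Given these, $c$ is uniform among $\prod_v\binom{Y_v}{Y'_v}$ possibilities, independently of the partitions of $V(Y')$ and $V(Y'')$. Hence $H(c\mid Y)=2\widetilde H(\nu/2)-\widetilde H(\nu)$. Iterating this, we find that for $Y=Y^{2^{-i}\nu}$ and colourings $c_1,c_2,\dots$,
\begin{equation}\label{eq:colour}
H(c_{l+1}\mid Y,c_1,\dots,c_l)=2^{-i}\Delta_{i+l}.
\end{equation}
By exchangeability, the sequence $(\Delta_i)$ is nonnegative and nonincreasing.

We call \emph{trimming} of $\nu$ any measure $\nu'$ obtained by replacing each particle, independently, by a random subset of itself, and discarding the empty sets. A trimming of a $u$-spread measure is $u$-spread. We use the Mecke formula~\cite{LP}: seen from one of its particles, the rest of a Poisson process is an independent copy of it. When $\EE Y^\nu_v\le1$ for all $v$, it gives
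\begin{equation}\label{eq:factorial}
\EE\sum_v\log\frac{Y_v^\nu!}{Y_v^{\nu'}!}\le\sum_v\EE\bigl[Y^\nu_v-Y^{\nu'}_v\bigr]\,\EE\log(1+Y_v^\nu)\le\|\nu\|-\|\nu'\|.
\end{equation}
In particular, $\phi_i(\nu)\ge-\|\nu\|$.

\subsection{Proof of Proposition~\ref{prop:key}}

We shall choose $\theta\in(0,1/2)$ small in terms of $\eta$, and then $u_0$ large. We assume from the start that $2^{-u}\le\theta$ and $\eta u\ge2$. Take an integer $j_0$ with $(1+\theta)^{j_0-2}>u$, and let $t:=2^{-j_0}$. We suppose that the conclusion fails for some $\nu$, and derive a contradiction.

\subsubsection*{Choice of the scale}
For a trimming $\nu'$ of $\nu$, put
$$\psi_i(\nu'):=\bigl((1-\eta)u-1\bigr)\|\nu'\|-\phi_i(\nu').$$
Our assumption gives $\psi_{j_0}(\nu)\ge\|\nu\|>0$, whereas $\psi_i(\nu')\le u\|\nu\|$ always holds.

The trimmings form a compact set on which each $\psi_i$ is continuous. Let $|\nu|$ be the total mass of $\nu$. Bounding $H(Y)$ from below by the entropy of the event $\{Y\ne0\}$, we get, for $i$ large,
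$$\phi_i(\nu')\ge\Bigl(\frac{i-\log|\nu|}{2|\Omega|}-1\Bigr)\|\nu'\|,$$
and so $\psi_i\le0$ on all trimmings. Hence $(1+\theta)^i\psi_i(\nu')$ attains its maximum over $i\ge0$ and $\nu'$, at some pair $(j,\nu')$. The choice of $j_0$ ensures that $j\ge3$. From now on $\nu$ denotes this optimal trimming, and $\psi:=\psi_j(\nu)>0$.

Maximality gives
$$\Delta_j\ge\frac{\theta}{1+\theta}\,\psi,\qquad\Delta_{j-3}+\Delta_{j-2}+\Delta_{j-1}\le\bigl((1+\theta)^3-1\bigr)\psi.$$
Since $(\Delta_i)$ is nonincreasing, the four numbers $\Delta_{j-3},\dots,\Delta_j$ are all equal to $(1+O(\theta))\,\theta\psi$. Set
$$\rho:=2^{-(j-2)},\qquad D:=\rho\,\theta\,\psi>0.$$
We write $o(D)$ for a quantity bounded by $D$ times a universal function of $\theta$ which tends to $0$ with $\theta$.

For every trimming $\nu'$ of $\nu$, maximality also gives
$$\psi_{j-2}(\nu')\le(1+\theta)^2\psi\le\psi_{j-2}(\nu)+3\theta\psi.$$
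Multiplying by $\rho$ and using~\eqref{eq:factorial}, we obtain
\begin{equation}\label{eq:extremal}
H(Y^{\rho\nu})-H(Y^{\rho\nu'})\le(1-\eta)\,u\,\rho\,\bigl(\|\nu\|-\|\nu'\|\bigr)+3D.
\end{equation}
Our aim is to find a trimming which violates this inequality.

\subsubsection*{Tiles}
A \emph{batch} is a Poisson process of intensity $\rho\nu$ in which each particle is decorated with its marks and with an independent fair bit. These bits form a colouring $c_0$. Take three independent batches, with superpositions $Y^1,Y^2,Y^3$, and let $Y:=Y^1+Y^2$. The function $c$ on $V(Y)$ which tells from which batch each copy comes is a second colouring. Let $c'$ be a third one.

By~\eqref{eq:colour}, the entropies of three successive colourings are $(1+O(\theta))D$ for one batch, and $(1+O(\theta))\,2D$ for $Y$. We apply Lemma~\ref{lem:partition} conditionally on the superposition, with the same rule for the three batches. This gives partitions $\cP^i$ of $V(Y^i)$, which are functions of $(Y^i,c_0|_{V(Y^i)})$, and a partition $\cQ$ of $V(Y)$, which is a function of $(Y,c_0)$. With $\cP:=\cP^1\cup\cP^2$, they satisfy
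\begin{gather}
\EE|\cP|\le2D+O(\theta D),\qquad\EE|\cQ|\le2D+O(\theta D),\notag\\
H\bigl(c\bmod\cA(\cQ)\mid Y,c_0\bigr)=O(\theta D),\label{eq:modQ}\\
H\bigl(c'\bmod\cA(\cP)\mid Y,c_0,c\bigr)=O(\theta D),\notag
\end{gather}
and~\eqref{eq:modQ} also holds for $c'$.

Let $\cJ$ be the finest common coarsening of $\cP$ and $\cQ$. Since $\cA(\cJ)=\cA(\cP)\cap\cA(\cQ)$,
$$2D-O(\theta D)\le H(c'\mid Y,c_0,c)\le\EE|\cJ|+O(\theta D).$$
At most $2(|\cP|-|\cJ|)$ parts of $\cP$ are not parts of $\cJ$, and similarly for $\cQ$. Regarding partitions as sets of parts, we deduce that
\begin{equation}\label{eq:match}
\EE|\cP\triangle\cQ|=O(\theta D),\qquad\EE|\cP^i|=(1+O(\theta))D.
\end{equation}
A part of $\cQ$ which meets two particles is split by $c$ with conditional probability at least $1/2$, and then it is not a part of $\cP$. So the expected number of parts of $\cQ$, and hence of $\cP$, which are not contained in a particle is $O(\theta D)$.

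Next we replace $\cP^i$ by a rule which looks at one particle at a time. Fix a decorated particle $W$ and a nonempty $F\subset W$. For $i=1,2$, let $E_i$ be the event that, when $W$ is added to batch $i$, the copies of the points of $F$ belonging to $W$ form a part of the partition $\cP^i$ of the enlarged batch. Let $E_{12}$ be the same event for $\cQ$, when $W$ is added to the union of the two batches. The events $E_1$ and $E_2$ are independent, with the same probability $p(W,F)$. By the Mecke formula and~\eqref{eq:match},
$$\rho\int\sum_{F\subset W}\PP(E_i\triangle E_{12})\,d\nu(W)=O(\theta D)\qquad(i=1,2),$$
where the integral includes the decorations. As $\PP(E_1\triangle E_2)=2p(1-p)\ge\min(p,1-p)$, we get
$$\rho\int\sum_{F\subset W}\min\bigl(p(W,F),1-p(W,F)\bigr)\,d\nu(W)=O(\theta D).$$

We say that $F$ is a \emph{tile} of $W$ if $p(W,F)>1/2$. Two intersecting sets cannot be distinct parts of one partition, so the tiles of a particle are pairwise disjoint. Let $\cT^i$ be the family of all tiles of the particles of batch $i$, seen as sets of copies. The \emph{support} of such a tile is the corresponding subset $F$ of $\Omega$. The last estimate and the Mecke formula show that
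\begin{equation}\label{eq:tiles}
\EE|\cP^i\triangle\cT^i|=O(\theta D).
\end{equation}
The number $N^i(F)$ of tiles of batch $i$ with support $F$ is a Poisson variable. Its mean $g(F)$ satisfies
\begin{equation}\label{eq:g}
\sum_Fg(F)=(1+O(\theta))D,\qquad\omega(F):=\log\frac1{g(F)}\ge u|F|,
\end{equation}
because $\nu$ is $u$-spread. From now on we only consider sets $F$ with $g(F)>0$. We fix a total order $\prec$ on them, along which $\omega$ is nonincreasing.

\subsubsection*{The two batches share the tiles evenly}
Let $\cM$ be the set of members of $\cQ\cap\cP\cap(\cT^1\cup\cT^2)$ whose support occurs only once in $\cT^1\cup\cT^2$. The expected number of tiles with a repeated support is at most $\sum_F(2g(F))^2=O(\theta D)$. So by~\eqref{eq:match} and~\eqref{eq:tiles}, each of $\cQ$, $\cP$ and $\cT^1\cup\cT^2$ has on average $O(\theta D)$ members outside $\cM$.

Let $\bF$ be the set of supports of the members of $\cM$ coming from batch $1$, and put
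$$R:=Y^1-\sum_{F\in\bF}\one_F,\qquad Z:=(R,\bF).$$
By concavity of the binary entropy function $h_2$, selecting $O(\theta D)$ members on average from a known family of average size $O(D)$ costs entropy $o(D)$. Therefore
\begin{equation}\label{eq:cheap}
H(\cM\mid Y,c_0)=o(D),\qquad H\bigl(Z\mid Y^1,c_0|_{V(Y^1)}\bigr)=o(D).
\end{equation}

Let $\cG$ be the $\sigma$-algebra generated by $Y$, $c_0$, $\cM$ and the values of $c$ outside $\bigcup\cM$. Given $Y$, $c_0$ and $\cM$, these values are determined by $c\bmod\cA(\cQ)$ and one bit for each part in $\cQ\setminus\cM$. Hence, by~\eqref{eq:modQ} and~\eqref{eq:cheap},
\begin{equation}\label{eq:free}
H(c\mid\cG)\ge H(c\mid Y,c_0)-o(D)\ge\EE|\cM|-o(D).
\end{equation}
Given $\cG$, the colouring $c$ amounts to one bit for each member of $\cM$. We order these members by their supports. For a family $\cH$ of sets, write $N^i(\cH):=\sum_{F\in\cH}N^i(F)$.

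\smallskip
\noindent\textbf{Claim.}
\emph{Let $Z'$ be a random variable with $I(c;Z'\mid\cG)=o(D)$. Let $\cH$ be a random family such that, for each member of $\cM$, whether its support is in $\cH$ is determined by $\cG$, $Z'$ and the bits of the earlier members. Then $|\EE N^1(\cH)-\EE N^2(\cH)|=o(D)$.}
\smallskip

Indeed, let $p_P$ be the probability that $P\in\cM$ comes from batch $1$, given $\cG$, $Z'$ and the earlier bits. The chain rule and~\eqref{eq:free} give $\EE\sum_{P}(1-h_2(p_P))=o(D)$. Since $1-h_2(p)\ge(2p-1)^2/2$, the Cauchy--Schwarz inequality gives $\EE\sum_P|2p_P-1|=o(D)$. This bounds the contribution of $\cM$ to the difference, and the other tiles contribute $O(\theta D)$. The claim is proved.

Now define
$$\lambda(F):=\PP\bigl(F\in\bF\bigm|R,\ \{F'\in\bF:F'\prec F\}\bigr),\qquad\cH:=\{F:\lambda(F)>g(F)/\theta\}.$$
The family $\cH$ is a function of $Z$, and we estimate it in three steps.
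\begin{itemize}
\item The variable $R$ is $\cG$-measurable. So the claim applies with $Z'$ constant, and gives $\EE N^1(\cH)\le\EE N^2(\cH)+o(D)$.
\item Batch $1$ is independent of batches $2$ and $3$. By~\eqref{eq:cheap}, the mutual information between $Z$ and these two batches is therefore $o(D)$. We apply the claim to the pair of batches $(2,3)$, with its own $\cM$, $\cG$ and $c$, and with $Z':=Z$. It gives $\EE N^2(\cH)\le\EE N^3(\cH)+o(D)$.
\item Batch $3$ is independent of $Z$, so
$$\EE N^3(\cH)=\EE\sum_{F\in\cH}g(F)\le\theta\,\EE\sum_F\lambda(F)=\theta\,\EE|\bF|=O(\theta D).$$
\end{itemize}
Hence $\EE N^1(\cH)=o(D)$. If we set $b(F):=g(F)-\PP(F\in\bF\setminus\cH)$, we have thus proved that
\begin{equation}\label{eq:b}
0\le b(F)\le g(F),\qquad\sum_Fb(F)=o(D).
\end{equation}

\subsubsection*{Removing the tiles}
For $L\ge u$, the family $\cF_L:=\{F:\omega(F)\le L\}$ is a final segment for $\prec$. By the chain rule and the definition of $\cH$,
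\begin{align*}
H\bigl(\bF\cap\cF_L\bigm|R,\ \bF\setminus\cF_L\bigr)&\ge\EE\sum_{F\in\bF\cap\cF_L}\log\frac1{\lambda(F)}\\
&\ge\sum_{F\in\cF_L}\bigl(g(F)-b(F)\bigr)\Bigl(\omega(F)-\log\frac1\theta\Bigr).
\end{align*}
On the other hand, $H(Z)\le H(Y^1)+O(D)$, by~\eqref{eq:cheap} and because $H(c_0|_{V(Y^1)}\mid Y^1)=O(D)$. Therefore
$$H(R,\ \bF\setminus\cF_L)\le H(Y^1)-\sum_{\cF_L}(g-b)\,\omega+O\Bigl(D\log\frac1\theta\Bigr).$$

Let $\nu'$ be the trimming which deletes from each particle its tiles in $\cF_L$. Applied to batch $1$, it produces the superposition
$$Y^{\rho\nu'}=R+\sum_{F\in\bF\setminus\cF_L}\one_F-\sum_{F\in\cF_L}\bigl(N^1(F)-\one_{\{F\in\bF\}}\bigr)\one_F.$$
The nonnegative integer $N^1(F)-\one_{\{F\in\bF\}}$ has mean at most $b=b(F)\le1$. Its entropy is thus at most $b\log(1/b)+2b\le b\,\omega(F)+O(g(F))$. It follows that
$$H(Y^1)-H(Y^{\rho\nu'})\ge\sum_{\cF_L}(g-2b)\,\omega-O\Bigl(D\log\frac1\theta\Bigr).$$
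By~\eqref{eq:extremal} and~\eqref{eq:g}, the left-hand side is at most
$$(1-\eta)\,u\sum_{F\in\cF_L}g(F)|F|+3D\le(1-\eta)\sum_{\cF_L}g\,\omega+3D.$$
So, for every $L\ge u$,
$$\sum_{F:\ \omega(F)\le L}\bigl(\eta g(F)-2b(F)\bigr)\,\omega(F)\le O\Bigl(D\log\frac1\theta\Bigr).$$
We integrate against $dL/L^2$ on $[u,\infty)$. Since $\omega\ge u$, this yields
$$\eta\sum_Fg(F)-2\sum_Fb(F)\le O\Bigl(\frac Du\log\frac1\theta\Bigr).$$
By~\eqref{eq:g} and~\eqref{eq:b}, the left-hand side is at least $\eta D/2$ if $\theta$ is small enough in terms of $\eta$. This is a contradiction once $u$ is large enough in terms of $\theta$ and $\eta$. \qed

\section{Lower bounds on Poisson entropy}\label{sec:poisson}

\subsection{Spread sets}

Let $A\subset X$ have finite measure, and let $\sigma:A\to\Sigma$ be a measurable labelling by a finite alphabet. For a finite nonempty $F\subset\ZZ\times\Sigma$, the set of \emph{occurrences} of $F$ is
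$$O_F:=\{x\in X:\ T^nx\in A\text{ and }\sigma(T^nx)=a\text{ for all }(n,a)\in F\}.$$
We say that $(A,\sigma)$ is \emph{$u$-spread} if $\mu(O_F)\le2^{-u|F|}$ for every such $F$.

\begin{coro}\label{cor:spread}
There is a universal function $\delta(u)$, tending to $0$ as $u\to\infty$, such that if $T$ is of type $\mathbf{II}_\infty$ and $(A,\sigma)$ is $u$-spread, then
$$\hpo(T)\ge(1-\delta(u))\,u\,\mu(A).$$
\end{coro}

\begin{proof}
Let $\Omega:=\{0,\dots,N-1\}\times\Sigma$ and
$$W(x):=\{(n,\sigma(T^nx)):\ 0\le n<N,\ T^nx\in A\}.$$
Let $\nu$ be the image under $W$ of the restriction of $\mu$ to $\{W\neq\emptyset\}$. Then $\nu$ is $u$-spread and $\|\nu\|=N\mu(A)$. In the Poisson suspension of intensity $t\mu$, consider the stationary process which counts the points of $A$ with each label. Its first $N$ values have the law of $Y^{t\nu}$. If $u\ge u_0(\eta)$ and $t=t(\eta,u)$, Proposition~\ref{prop:key} shows that this process has entropy at least $(1-2\eta)\,u\,t\,\mu(A)$. By linearity, its entropy is at most $t\,\hpo(T)$.
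\end{proof}

\subsection{Proof of Theorem~\ref{th:ineq}}

It remains to find spread sets from Krengel entropy. Inducing keeps the order of the visits to a set and forgets their times. The next lemma says that interleaving rigid patterns creates few different orders, however large the gaps inside the patterns may be. The count by forests is in the spirit of the enumeration of regions in deformations of the braid arrangement~\cite{PS}.

A \emph{shape} is a finite nonempty subset of $\ZZ\times\Sigma$ whose points have distinct times (first coordinates), the smallest being $0$. Let $\cS$ be a family of shapes. A word is \emph{$\cS$-readable} if it is obtained by reading, in increasing time, the labels of a union of time-translates of members of $\cS$ which occupy pairwise disjoint sets of times.

\begin{lemma}\label{lem:count}
If $\sum_{F\in\cS}2^{-u|F|}/|F|\le1$, then there are at most $(4e2^u)^n$ $\cS$-readable words of length $n$.
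\end{lemma}

\begin{proof}
Realize a given word by translating shapes $F_1,\dots,F_k$ by integers $s_1,\dots,s_k\ge0$, chosen so that $\sum s_i$ is minimal. Join two indices when the corresponding translates have points at consecutive times. Every connected component contains an index with $s_i=0$, since otherwise we could shift the whole component by $-1$ without changing the word. Choose a spanning forest rooted at such indices.

The vector $(s_i)$ is then determined by the following data for each $i$: either the fact that $i$ is a root, or a point of $F_i$, a point of the parent shape, and the sign of the difference between their times. There are at most $1+2n|F_i|\le3n|F_i|$ choices for each $i$. The $k!$ renumberings of the translates give distinct configurations $(F_i,s_i)_i$ with such a description, and a configuration determines the word. Hence the number of words is at most
$$\sum_{k\ge1}\frac{n^k}{k!}\sum_{\substack{F_1,\dots,F_k\in\cS\\ \sum|F_i|=n}}\ \prod_{i=1}^k3|F_i|.$$
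Since $3l^2\le4^l$ for $l\ge1$, each product is at most $4^n2^{un}\prod_i\bigl(2^{-u|F_i|}/|F_i|\bigr)$. So the inner sum is at most $4^n2^{un}$, and the lemma follows.
\end{proof}

The greedy removal in the next proof is analogous to the spread approximations of Kupavskii and Zakharov~\cite{KZ}.

\begin{lemma}\label{lem:extract}
Let $\eta\in(0,1/2)$, and let $q=|\Sigma|$ be large enough in terms of $\eta$. Suppose that $T$ is of type $\mathbf{II}_\infty$, that $0<\mu(A)\le1$, and that $\sigma:A\to\Sigma$ satisfies
$$h(T_A,\sigma)\ge(1-\eta^3/2)\log q.$$
Then there is $A'\subset A$ with $\mu(A')\ge(1-2\eta)\mu(A)$ such that $(A',\sigma)$ is $u$-spread for $u:=(1-\eta)\log q$.
\end{lemma}

\begin{proof}
We go through the countably many shapes in turn, starting with $A'=A$. When $F$ is considered, let $O$ be the set of its occurrences relative to the current set $A'$. If $\mu(O)\le2^{-u|F|}$, we do nothing. Otherwise we put $F$ in $\cS$, and choose a measurable $O'\subset O$, maximal modulo null sets, such that the sets $T^nO'$ are pairwise disjoint as $n$ ranges over the times of $F$. We remove these sets from $A'$.

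Since $T$ is aperiodic, maximality implies that the sets $T^{n-n'}O'$ cover $O$, where $n,n'$ range over the times of $F$. So no occurrence of $F$ remains, and the removed measure is at least $\mu(O)/|F|$. The final set $A'$ is therefore $u$-spread, and
$$\sum_{F\in\cS}2^{-u|F|}/|F|\le\mu(A)\le1.$$
Along each orbit, $A\setminus A'$ is partitioned into finite groups, each of which is a translate of a member of $\cS$.

For $x\in A$, consider the points $x,T_Ax,\dots,T_A^{w-1}x$. Let $J_w(x)$ be the set of indices of those which belong to a group entirely contained in this list. The groups being finite, stationarity gives
$$\frac1w\int|J_w|\,d\mu_A\longrightarrow\mu_A(A\setminus A').$$
The labels indexed by $J_w(x)$ form an $\cS$-readable word. By Lemma~\ref{lem:count}, on the event $\{|J_w|\ge\eta w\}$ the word formed by all $w$ labels takes at most
$$2^wq^w\bigl(4eq^{-\eta}\bigr)^{\eta w}\le q^{(1-\eta^2/2)w}$$
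values, if $q$ is large. Let $p_w$ be the $\mu_A$-probability of this event. Bounding the entropy of the word, we get
$$w(1-\eta^3/2)\log q\le1+w\,(1-p_w\eta^2/2)\log q.$$
Hence $\limsup p_w\le\eta$, and so $\mu_A(A\setminus A')\le2\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ineq}]
The space splits into a part of type $\mathbf{II}_\infty$ and countably many invariant sets of finite measure. On the latter, the two entropies coincide~\cite{Roy,JMRR}. Both entropies are additive over countable invariant partitions, so we may assume that $T$ is of type $\mathbf{II}_\infty$.

Let $0<a<\hkr(T)$, and choose $A_0$ of finite measure with $\mu(A_0)h(T_{A_0})>a$. Let $f(x)$ be the entropy of the ergodic component of $T_{A_0}$ at $x$. Then $\int_{A_0}f\,d\mu=\mu(A_0)h(T_{A_0})$, so there is $M<\infty$ with $\int_{A_0}\min(f,M)\,d\mu>a$.

Fix $\eta\in(0,1/2)$ and let $q$ be large. The components of positive entropy are nonatomic. So we can choose $A\subset A_0$ with conditional measure $\min(f,M)/\log q$ in each component. Then $\mu(A)\le1$ and $\mu(A)\log q>a$. By Abramov's formula, almost every ergodic component of $T_A$ has entropy at least $\log q$.

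By Sinai's factor theorem~\cite{Si}, each of these components has a labelling by $q$ symbols with entropy $\log q$. Entropy is continuous in the labelling. So we may take it instead from a fixed countable family, that of the labellings measurable for a countable generating algebra, at the cost of at most $(\eta^3/2)\log q$ in entropy. Choosing on each component the first suitable member of this family gives a measurable $\sigma$ with $h(T_A,\sigma)\ge(1-\eta^3/2)\log q$.

Lemma~\ref{lem:extract} and Corollary~\ref{cor:spread} now give
$$\hpo(T)\ge\bigl(1-\delta((1-\eta)\log q)\bigr)(1-\eta)(1-2\eta)\,a.$$
We let $q\to\infty$, then $\eta\to0$, and finally $a\to\hkr(T)$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:range}}\label{sec:examples}

We return to the transformation $T$ of Section~\ref{sec:construction}, and show that its factor $\cC$ has Poisson entropy $m(d+s)$.

For the upper bound, consider the process which counts the points of the suspension in each of the sets $B_{n,\tau}$. There are $m/(L_n\rho_n)$ types, and a Poisson variable of mean $\rho_n\le1$ has entropy at most $\rho_n(\log(1/\rho_n)+2)$. So the entropy of this process is at most
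$$\frac m{L_n}\Bigl(\log\frac1{\rho_n}+2\Bigr),$$
which tends to $m(d+s)$ by~\eqref{eq:rho}. Each level of the towers traversed by the $n$-blocks of the various types is a finite union of levels of the towers of stage $n+1$, and all these levels generate $\cC$. Hence the factors generated by our processes increase to $\cC^*$. This proves the upper bound.

For the lower bound, let $0<e<d+s$. By~\eqref{eq:rho}, if $n$ is large, then $L_l\rho_l\le2^{-eL_l}$ for all $l\ge n$. We claim that $B_n$, labelled by the types, is $eL_n$-spread. If $|F|=1$, then $\mu(O_F)=\rho_n\le2^{-eL_n}$. Suppose that $|F|\ge2$ and $\mu(O_F)>0$. By Lemma~\ref{lem:sidon}, the first and last points of an occurrence of $F$ have a signature $(l,\tau,i,j)$ which depends only on $F$. Moreover $l\ge n$, since an $n$-block contains only one point of $B_n$. So every occurrence lies in an $(l+1)$-block of type $\tau$. It follows that $|F|\le L_{l+1}/L_n$, and that
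$$\mu(O_F)\le L_{l+1}\rho_{l+1}\le2^{-eL_{l+1}}\le2^{-eL_n|F|}.$$
This proves the claim. By Corollary~\ref{cor:spread}, the Poisson entropy of $\cC$ is at least $(1-\delta(eL_n))\,em$. Letting $n\to\infty$ and $e\to d+s$ gives the lower bound.

With~\eqref{eq:relative} and~\eqref{eq:pakr}, we conclude that
$$\bigl(\hpa(T),\,\hkr(T),\,\hpo(T)\bigr)=m\cdot\bigl(H(\Gamma),\ H(\Gamma)+d,\ H(\Gamma)+d+s\bigr).$$
Given $\alpha\le\beta\le\gamma$, we choose
$$(m,d,s):=\begin{cases}(1,\infty,0)&\text{if }\beta=\infty,\\ (1,0,\gamma-\beta)&\text{if }\alpha=\beta<\infty,\\ \bigl(\beta-\alpha,\ 1,\ \frac{\gamma-\beta}{\beta-\alpha}\bigr)&\text{if }\alpha<\beta<\infty,\end{cases}$$
and we take $\Gamma$ with $H(\Gamma)=\alpha/m$. \qed

\section{Comments and open questions}

By Theorem~\ref{th:ineq}, any sufficient condition for zero Poisson entropy is also one for zero Krengel entropy. This applies in particular to the spectral criterion of~\cite[Section~10]{JMRR}.

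When $\Gamma$ is a single point, Lemma~\ref{lem:generator} says that every set of finite positive measure is a one-sided generator. The transformation then has no proper $\sigma$-finite factor, although its Krengel entropy can take any value. So positive Krengel entropy does not provide factors of smaller entropy, in contrast with the probability-preserving case. Since the three entropies agree for quasi-finite transformations, none of our examples with $\alpha<\gamma$ is quasi-finite.

Corollary~\ref{cor:spread} is sharp for the factors $\cC$ of Section~\ref{sec:construction}. Is Poisson entropy always the limit, as $u\to\infty$, of the supremum of $u\,\mu(A)$ over all $u$-spread labelled sets? This would describe it without reference to the suspension. It would also be interesting to have a proof of Proposition~\ref{prop:key} which does not rely on~\cite{GGMT}.

\end{document}
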